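\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\title{A note on non-uniqueness for the 2D modified Zakharov-Kuznetsov equation below $H^{1/4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\cR{\mathcal{R}}
\def\cC{\mathcal{C}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cJ{\mathcal{J}}
\def\Re{\operatorname{Re}}
\newcommand\av[1]{\langle #1 \rangle}

\begin{document}
\maketitle

\noindent {\bf Abstract.}\, The equation $\partial_tu+\Delta\partial_xu\pm u^2\partial_xu=0$ is known to be locally well-posed in $H^s(\R^2)$ for $s\ge 1/4$, while its scaling index is $0$. We prove that $1/4$ is the exact threshold, even if the flow is only required to be continuous. For every $0\le s<1/4$, each datum in a dense subset of the $H^s$ data of small mass gives rise to a continuum of solutions in $C([0,T],H^s)$, all of which are strong limits of smooth solutions. For small mass we also show that existence persists slightly below $1/4$, and that generic data have a unique limit solution down to $L^2$.
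\\

\noindent
{\bf Keywords:} KdV-like equations, Cauchy problem, non-uniqueness\\
{\bf AMS Classification:} 35Q53, 35A02, 35B30

\section{Introduction}
This note deals with real-valued solutions of the generalized Zakharov-Kuznetsov equations $u_t+\Delta u_x+u^ku_x=0$ in the plane. For $k=1$ this is the model of \cite{ZK} for ion-acoustic waves in a magnetized plasma.

The scaling index is $s_k=1-2/k$, and Ribaud and Vento \cite{RV} asked whether, for $k\ge2$, the problem is well-posed in $H^s(\R^2)$ whenever $s>s_k$. They proved it for $k\ge4$, and obtained $s>5/12$ for $k=3$ and $s>1/4$ for $k=2$. Gr\"unrock \cite{G} then reached $s_k$ for all $k\ge3$. The remaining case is the modified equation
\begin{equation}\label{mzk}
u_t+\Delta u_x+\sigma u^2u_x=0,
\end{equation}
for which we allow both signs $\sigma=\pm1$. We show that in this case the answer is negative in the whole range $0\le s<1/4$.

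Let $m_0>0$ be a small absolute constant and $B^s=\{u_0\in H^s(\R^2):\|u_0\|_{L^2}<m_0\}$. By the $H^1$ theory \cite{BL,LP} and persistence of regularity, each $u_0\in B^0\cap H^\infty$ generates a unique global solution in $C(\R,H^\infty)$, with constant $L^2$ norm. We call these the \emph{smooth solutions}.

\begin{theorem}\label{th1}
Let $0\le s<1/4$. There is a dense subset of $B^s$ whose elements $u_0$ have the following property. There exist $T>0$ and distributional solutions
\[
u^\mu\in C([0,T],H^s(\R^2))\cap L^4([0,T]\times\R^2),\qquad \mu\in[0,1],
\]
of \eqref{mzk} with $u^\mu(0)=u_0$, such that
\begin{itemize}
\item[(i)] each $u^\mu$ is a limit in $C([0,T],H^s)$ of smooth solutions;
\item[(ii)] if $\mu\ne\mu'$, then $u^\mu$ and $u^{\mu'}$ coincide on no interval $[0,T']$, $T'>0$.
\end{itemize}
In particular, there is no $T'>0$ and no nonempty open subset of $B^s$ on which the smooth flow extends continuously, even as a map into $\mathcal D'((0,T')\times\R^2)$.
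\end{theorem}

Two parts of the Cauchy theory do survive below $1/4$.

\begin{theorem}\label{th2}
{\rm (i)} Let $\frac14-\frac1{500}\le s<\frac14$ and $u_0\in B^s$. There is $T=T(\|u_0\|_{H^s})>0$ such that every sequence of smooth solutions whose data tend to $u_0$ in $H^s$ has a subsequence converging in $C([0,T],H^s)$ to a solution $u\in L^4([0,T]\times\R^2)$ of \eqref{mzk}.

{\rm (ii)} Let $0\le s<1/4$. For every $u_0$ in a dense $G_\delta$ subset of $B^s$, there is a solution $u\in C([0,\infty),L^2)$ of \eqref{mzk} such that every sequence of smooth solutions whose data tend to $u_0$ in $L^2$ converges to $u$ in $C([0,T],L^2)$, for all $T>0$.
\end{theorem}

The closest earlier result is due to Kinoshita \cite{K}, who proved local well-posedness for $s\ge1/4$ and showed that the flow is not $C^3$ for $s<1/4$. This excludes an iterative method, but leaves open well-posedness with a continuous flow. The distinction matters: the modified KdV equation also loses uniform continuity below $H^{1/4}(\R)$ \cite{CCT}, and yet it is well-posed for all $s>-1/2$ \cite{HKV}. By \cite{K} and Theorem \ref{th1}, equation \eqref{mzk} is locally well-posed in $H^s(\R^2)$, $s\ge0$, \emph{if and only if} $s\ge1/4$. For well-posedness in smaller spaces with the scaling of $L^2$, see Correia and Kinoshita \cite{CK}. Non-uniqueness for KdV-type equations has been obtained in classes of very weak solutions, see for instance \cite{GMPR}; the solutions of Theorem \ref{th1} are strong limits of smooth ones and conserve mass. Part (ii) of Theorem \ref{th2} shows that the dense set in Theorem \ref{th1} cannot contain an open set. The range in part (i) is not optimized, and we do not know whether it extends to all $s>0$.

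The datum of Theorem \ref{th1} is a sum of wave packets with rapidly increasing frequencies, placed farther and farther to the right. The frequencies lie near a line where the dispersion degenerates, as in the counterexample of \cite{K}. The envelope of each packet obeys, to leading order,
\[
\partial_\tau B+i\sigma(\partial_\omega^2B+|B|^2B)=0
\]
in a transverse variable $\omega$, so it is subject to the Benjamin-Feir instability \cite{BF}. A tiny transverse ripple on a packet therefore grows. The packet then overtakes the previous, slower one, and prints on it a tiny copy of the ripple, which grows in turn. The times needed for these steps are summable, so a signal can descend from infinite frequency without being visible in the datum.

The picture of errors descending through infinitely many scales goes back to Lorenz \cite{Lo}. Coiculescu and Palasek \cite{CP} obtained non-uniqueness for the Navier-Stokes equations from a lacunary inverse cascade, with a different mechanism. The Schr\"odinger approximation of wave packets is used for ill-posedness in \cite{CCT}, and we follow Grenier \cite{Gre} in treating an instability by high order approximate solutions. Our main estimate is a weighted energy bound based on Kato's smoothing identity \cite{Ka}. It captures the exact growth rate of the instability and discards the packets which have already gone by. Theorem \ref{th2}(i) is proved by the short time method of \cite{KT,CHT}.

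\section{Proof of the main results}
As in \cite{GH}, the change of variables $(x,y)\mapsto4^{-1/3}(x+\sqrt3y,x-\sqrt3y)$, followed by multiplication of $u$ by a constant, turns \eqref{mzk} into
\begin{equation}\label{sym}
\cR(u):=u_t+Lu+\frac\sigma3D(u^3)=0,\qquad L=\partial_x^3+\partial_y^3,\quad D=\partial_x+\partial_y.
\end{equation}
We work with \eqref{sym} and set $z=x+y$. A bound by $\lambda^{c^+}$ means a bound by $C_\delta\lambda^{c+\delta}$ for every $\delta>0$.

Let $u$ be a smooth solution, $U\in C^1_tH^\infty$ a real function, and $w=u-U$. Let $\Phi(t,z)$ be bounded with bounded derivatives, and write $\Phi'=\partial_z\Phi$. Integration by parts gives
\begin{align}
\frac d{dt}\int\Phi w^2+3\int\Phi'|\nabla w|^2={}&\int(\Phi_t+2\Phi''')w^2-\sigma\int\Phi\Big(D(U^2)w^2+\frac23DU\,w^3\Big)\nonumber\\
&+\sigma\int\Phi'\Big(2U^2w^2+\frac83Uw^3+w^4\Big)-2\int\Phi\,\cR(U)w.\label{kato}
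\end{align}
On the strips $\Sigma_l=\{l\le z\le l+1\}$ we have the Gagliardo-Nirenberg inequalities
\begin{equation}\label{gn}
\int_{\Sigma_l}|w|^p\lesssim\|w\|_{L^2(\Sigma_l)}^2\|w\|_{H^1(\Sigma_l)}^{p-2},\qquad p=3,4.
\end{equation}
In particular, if $|\Phi''|\lesssim\Phi'$, then
\begin{equation}\label{gn2}
\int\Phi'w^4\lesssim\|w\|_{L^2}^2\int\Phi'(|\nabla w|^2+w^2).
\end{equation}

\subsection{The case of a single packet}
Fix an integer $n\ge20$ and a real $g\in C_c^\infty\cap B^0$. Let $\lambda_1$ be large in terms of $n$ and $g$, and set for $j\ge1$
\[
N_j=\lambda_j^n,\qquad\lambda_{j+1}=N_j^{10},\qquad M_j=\frac{\sigma\lambda_j}3,\qquad a_j=\Big(\frac{\lambda_j}{N_j}\Big)^{1/2},
\]
\[
\ell_j=\frac{N_j^2}{\lambda_j},\qquad\eps_j=\frac43N_jN_{j+1}^{-5/2},\qquad Q_j=\{|x|+|y|\le N_j^2\}.
\]
We also set $Q_0=\{|x|+|y|\le\lambda_1\}$, which contains the support of $g$. In Sections 2.1 to 2.3, constants may depend on $n$ and $g$, but not on $j$, $\lambda_1$ or the parameter $\mu\in[0,1]$.

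Let $\chi(X,Y)=\chi_0(X)\chi_0(Y)$, where $\chi_0\in C_c^\infty((-2,2))$, $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1,1]$. Define $S(\tau,X,Y)$ and $G(\tau)$ by
\[
S_{\tau\tau}=(2\chi^2-1)S,\quad S|_{\tau=0}=0,\quad S_\tau|_{\tau=0}=1,\qquad G(\tau)=\int(\chi^2S)(\tau,X,0)\,dX.
\]
For $\tau\ge0$ we have $-\tau\le S\le\sinh\tau$, and $S=\sinh\tau$ where $\chi=1$. Hence $2\sinh\tau-2\tau\le G(\tau)\le4\sinh\tau$, and we can choose $\tau_j$ such that
\begin{equation}\label{tau}
\eps_jG(\tau_j)=\lambda_j^{-1},\qquad e^{\tau_j}\sim(\lambda_j\eps_j)^{-1},\qquad\tau_j\sim\log\lambda_j.
\end{equation}
Put $T_j=\tau_j/\lambda_j$ and $t_j^\pm=T_j\pm N_j^{-3/2}$. Define phases by $\varphi_1=0$ and $\varphi_{j-1}=\varphi_j+3M_j^2T_j$.

We now fix $j$ and drop it from the notation, except in $\tau_j$ and $T_j$. The $j$-th packet is described by the variables
\[
\tau=\lambda t,\qquad X=N^{-1/2}\big(x+3N^2(t-T_j)\big),\qquad Y=\lambda^{-2}y,
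\]
\[
\theta=Nx+My+(N^3+M^3)t,\qquad\omega=y+3M^2t.
\]
It occupies the rectangle $\Pi(t)=\{|X|\le2,\ |Y|\le2\}$, which stays well inside $Q_j$ for $0\le t\le t^+$. Moreover
\begin{equation}\label{pos}
\begin{gathered}
\Pi(t)\subset\{2\ell\le z\le4N^2T_j\}\quad\text{for }0\le t\le T_j-1/\lambda,\\
\Pi(t)\subset\{x\ge N^{1/2}\}\quad\text{for }t\le t^-,\qquad\Pi(t^+)\subset\{x\le-N^{1/2}\}.
\end{gathered}
\end{equation}
We will use the identity
\begin{align}
e^{-im\theta}(\partial_t+L)(fe^{im\theta})={}&\big[\partial_t+i(m-m^3)(N^3+M^3)-3m^2(N^2\partial_x+M^2\partial_y)\nonumber\\
&+3im(N\partial_x^2+M\partial_y^2)+L\big]f.\label{conj}
\end{align}

A \emph{profile} is a trigonometric polynomial in $(\theta,\omega)$ of bounded degree, whose coefficients are smooth functions of $(\tau,X,Y)\in[0,\tau_j+1]\times\R^2$ supported in $|X|,|Y|\le2$. For a family $f=(f^\mu)_{\mu\in[0,1]}$ of profiles, we write $f\prec\rho$ if $f^0$ is independent of $\omega$ and, for every derivative $\partial^\alpha$ in the five variables,
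\[
|\partial^\alpha f^0|\lesssim_\alpha\lambda^{0^+}\rho,\qquad|\partial^\alpha(f^\mu-f^0)|\lesssim_\alpha\lambda^{0^+}\rho\,e^{\tau-\tau_j}.
\]
This relation is compatible with products. Let $B=\chi e^{-i\sigma\chi^2\tau}$, so that $B\prec1$.

\begin{lemma}\label{lem1}
There are real profiles $V^\mu$, containing only odd harmonics in $\theta$, such that the functions $v^\mu(t,x,y)=aV^\mu(\tau,X,Y,\theta,\omega)$ have the following properties.
\begin{itemize}
\item[(a)] $V-2\Re(Be^{i\theta})\prec\lambda^{-1}$ and $|\cR(v^\mu)|\le N_{j+2}^{-4}$.
\item[(b)] Up to a profile whose derivatives of all orders $\ge0$ are $O(\lambda^{-2^+})$,
\[
V^\mu-V^0=2\mu\eps\cos(\omega+\varphi)\Re\big((S-i\sigma S_\tau)Be^{i\theta}\big).
\]
\item[(c)] At $t=0$,
\[
\big\|v^\mu-v^0+\sigma\mu\eps N^{-1}D\big(v^0\cos(y+\varphi)\big)\big\|_{L^2}\lesssim\eps\lambda^{-1}N^{-3}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
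Write $V=\sum V_me^{im\theta}$ and $\cR(aV)=a\lambda\sum\cP_m(V)e^{im\theta}$. Let $\cO$ stand for any differential operator in $(\tau,X,Y,\omega)$ with bounded constant coefficients. Since $3M=\sigma\lambda$ and $a^2N=\lambda$, \eqref{conj} gives
\begin{align*}
\cP_1(V)&=(\partial_\tau+i\sigma\partial_\omega^2+\lambda^{-1}\cO)V_1+\frac\sigma3(i+\lambda^{-1}\cO)(V^3)_1,\\
\cP_m(V)&=\lambda^{-1}\big(i(m-m^3)(N^3+M^3)+N^{3/2}\cO\big)V_m+\cO(V^3)_m,\qquad|m|\ge3.
\end{align*}
The linearization at $B$ of the leading part of $\cP_1$, applied to $e^{-i\sigma\chi^2\tau}p$, leads to the equation
\begin{equation}\label{lin}
p_\tau+i\sigma(p_{\omega\omega}+2\chi^2\Re p)=f.
\end{equation}
This is a linear ODE for each $(X,Y)$, which preserves the degree in $\omega$ and the support in $(X,Y)$. Since $\chi\le1$, we have $\partial_\tau\|p\|_{L^2_\omega}\le\|p\|_{L^2_\omega}+\|f\|_{L^2_\omega}$. If $f$ and $p(0)$ are independent of $\omega$, the system for $(\Re p,\operatorname{Im}p)$ is nilpotent and costs only powers of $\tau_j$. Derivatives in $(X,Y)$ solve \eqref{lin} with sources involving fewer derivatives, and derivatives in $\tau$ are given by the equation. As $\tau_j\sim\log\lambda$, it follows that $f\prec\rho$ implies $p\prec\rho$, provided that $p^0(0)=0$ and that $p^\mu(0)$ and its derivatives are $O(\rho e^{-\tau_j})$.

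We construct $V^{(k)}$ by induction so that
\[
V^{(k)}-V^{(0)}\prec\lambda^{-1},\qquad\cP_1(V^{(k)})\prec\lambda^{-k-1},\qquad\cP_m(V^{(k)})\prec\lambda^{-k}\quad(|m|\ge3).
\]
This holds for $V^{(0)}=2\Re(Be^{i\theta})$. To pass from $k$ to $k+1$, we add to the harmonic $m$, $|m|\ge3$, the term
\[
-\frac{\lambda\,\cP_m(V^{(k)})}{i(m-m^3)(N^3+M^3)}\prec\lambda^{1-k}N^{-3}.
\]
To the harmonic $1$ we add $e^{-i\sigma\chi^2\tau}p$, and to the harmonic $-1$ its conjugate, where $p$ solves \eqref{lin} with $f=-e^{i\sigma\chi^2\tau}\cP_1(V^{(k)})$. We take $p(0)=0$ if $k\ge1$, while for $k=0$
\[
p^\mu(0)=-\sigma\mu\eps N^{-1}\big(i(N+M)+N^{-1/2}\partial_X+\partial_\omega+\lambda^{-2}\partial_Y\big)\big(\chi\cos(\omega+\varphi)\big).
\]
Since $\eps\sim\lambda^{-1}e^{-\tau_j}$, we have $p\prec\lambda^{-k-1}$ in both cases. The formulas for $\cP_m$ then give the bounds at rank $k+1$. Because $N_{j+2}=\lambda^{100n^3}$, we obtain (a) after a number of steps depending only on $n$.

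All corrections other than the first $p$ are $\prec\lambda^{-2}$. For this first $p$, the difference $p^\mu-p^0$ solves \eqref{lin} with $f=0$ and datum $-i\sigma\mu\eps\chi\cos(\omega+\varphi)+O(\eps\lambda/N)$. One checks directly that $\mu\eps\chi(S-i\sigma S_\tau)\cos(\omega+\varphi)$ solves \eqref{lin} with $f=0$, and its datum is the main term above. This proves (b).

In (c), the harmonics $\pm1$ cancel exactly by the choice of $p^\mu(0)$. The other harmonics of $V$ are $\prec\lambda N^{-3}$, so they contribute at most $\eps\lambda^{2^+}N^{-3}\,a|\Pi|^{1/2}$. Finally $a|\Pi|^{1/2}\sim\lambda^{3/2}N^{-1/4}\le\lambda^{-7/2}$.
\end{proof}

We record some consequences, writing $\av\cdot$ for the average in $\theta$. By (a),
\begin{equation}\label{size}
\|v^\mu(t)\|_{H^s}\lesssim\lambda^{3/2}N^{s-1/4}\quad(0\le s\le1),\qquad|\partial_t^k\partial_{x,y}^\alpha v^\mu|\lesssim N^{3k+|\alpha|},
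\end{equation}
and $|\partial_t^k(v^\mu-v^0)|\lesssim\eps N^{3k}$ for $\lambda t\le1$. By (a) and (b),
\begin{equation}\label{dens}
\av{(V^\mu)^2}=\av{(V^0)^2}+4\mu\eps\chi^2S\cos(\omega+\varphi)+O(\lambda^{-2^+}),
\end{equation}
where the error bound also holds for derivatives. Computing the norm of the main term of (b) on $\{|X|,|Y|\le1\}$ and using \eqref{tau}, we get
\begin{equation}\label{sep}
\|v^\mu(t^-)-v^{\mu'}(t^-)\|_{L^2}\ge\big(c|\mu-\mu'|-\lambda^{-1/2}\big)\lambda^{1/2}N^{-1/4}.
\end{equation}

\subsection{The case of two colliding packets}
The passage of the packet $j+1$ will translate the packet $j$ slightly, and we compensate for this in advance. Set
\[
d_j=\frac\sigma3\lambda_{j+1}N_{j+1}^{-5/2}\int\av{(V_{j+1}^0)^2}(\tau_{j+1},X,0)\,dX,\qquad\tilde v_j(t,x,y)=v_j^0(t,x+d_j,y+d_j).
\]
Thus $|d_j|\lesssim\lambda_{j+1}N_{j+1}^{-5/2}$. The datum of Theorem \ref{th1} is
\begin{equation}\label{datum}
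u_0=g+\sum_{j\ge1}\tilde v_j(0).
\end{equation}
It does not depend on $\mu$, and its terms have disjoint supports by \eqref{pos}.

Fix $j\ge2$ and write $\nu=N_{j-1}$, so that $\lambda=\nu^{10}$. Let $c_j$ be the Taylor polynomial in $t$, of order $K$, of the formal solution of \eqref{sym} with datum $g+\sum_{l\le j-2}\tilde v_l(0)$. Put
\[
b=b_j=c_j+\tilde v_{j-1},\qquad0\le t\le t_j^+.
\]
The first term is supported in $Q_{j-2}$ and the second in $Q_{j-1}\cap\{z\ge\ell_{j-1}\}$, and these sets are disjoint. By \eqref{size}, the coefficient of $t^k$ in $c_j$ has derivatives of order $\alpha$ bounded by $C\nu^{3k+|\alpha|}$. Also $t\nu^3\le\lambda^{-1/2}$ and $|\cR(c_j)|\lesssim\nu^3(t\nu^3)^K$. Choosing $K=K(n)$ large, we get
\begin{equation}\label{back}
|\partial_t^k\partial_{x,y}^\alpha b|\lesssim\nu^{3k+|\alpha|},\qquad|\cR(b)|\lesssim N_{j+1}^{-4}.
\end{equation}

\begin{lemma}\label{lem2}
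For $j\ge2$ there is a smooth real function $U=U_j^\mu$ on $[0,t_j^+]\times\R^2$, supported in $Q_j$ and equal to $b_j+v_j^\mu$ for $t\le t_j^-$, such that
\[
|U|\lesssim1,\qquad|\nabla U|\lesssim N,\qquad|\cR(U)|\lesssim N_{j+1}^{-4}.
\]
If $j\ge3$, the function $e=(U_j^\mu-b_{j-1}-v_{j-1}^\mu)(t_j^+)$ satisfies
\begin{equation}\label{e}
\|e\|_{L^2}\le\tfrac12\nu^{-4},\qquad\|e\|_{L^2(z\ge\ell_{j-1}/4)}\le\tfrac12\eps_{j-1}\nu^{-3}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Construction.} Write $v=v_j^\mu$. On $[t^-,t^+]$ we look for $U=b+v+r$, and treat $\theta$ as an independent variable. Let $\cC(\rho)$ be the class of real trigonometric polynomials $f=\sum f_m(t,x,y)e^{im\theta}$ of bounded degree such that
\[
|\partial_t^k\partial_{x,y}^\alpha f_m|\lesssim_{k,\alpha}\rho\,(\lambda N^2)^k\lambda^{|\alpha|},
\]
and such that $f_m$ is supported in $Q_{j-1}$ if $m$ is even, and in $\Pi(t)$ if $m\ne0$. Triple products respect these support conditions. We have $b\in\cC(1)$ and $v\in\cC(a)$, and $D$ maps $\cC(\rho)$ into $\cC(N\rho)$. Now $\cR(U)=\cR(b)+\cR(v)+\cQ(r)$ with
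\[
\cQ(r)=(\partial_t+L)r+\frac\sigma3D\big((b+v+r)^3-b^3-v^3\big).
\]
The term $\cQ(0)=\sigma D(b^2v+bv^2)$ lies in $\cC(Na)$, and it vanishes for $t$ near $t^-$ by \eqref{pos}.

For $f\in\cC(\rho)$ vanishing near $t^-$, define $\cJ f$ by
\[
(\cJ f)_m=\int_{t^-}^tf_m\big(t',x+3m^2N^2(t-t'),y\big)\,dt'\qquad(|m|\le1),
\]
\[
(\cJ f)_m=\frac{f_m}{i(m-m^3)(N^3+M^3)}\qquad(|m|\ge2).
\]
The support conditions are preserved, since $\Pi(t)$ moves with velocity $(-3N^2,0)$, and $\cJ f$ vanishes near $t^-$. By \eqref{conj} and $t^+-t^-=2N^{-3/2}$,
\[
\cJ f\in\cC(\rho N^{-3/2}),\qquad(\partial_t+L)\cJ f-f\in\cC(\rho\lambda^2N^{-1/2}).
\]
Adding $\cJ f$ to $r\in\cC(1)$ changes the nonlinear part of $\cQ$ by an element of $\cC(\rho N^{-1/2})$, as long as $\rho\le N^{3/2}$. Hence, starting from $r=0$, each step $r\mapsto r-\cJ\cQ(r)$ improves $\cQ(r)$ by a factor $\lambda^2N^{-1/2}\le\lambda^{-8}$. After a bounded number of steps we obtain
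\[
r\in\cC(aN^{-1/2}),\qquad\cQ(r)\in\cC(N_{j+1}^{-4}).
\]
We extend $r$ by zero to $t\le t^-$, where $b$ and $v$ have disjoint supports. This proves the first assertion.

\emph{The global bound.} The functions $v$ and $r$ have $L^2$ norm $O(\lambda^{-1})=O(\nu^{-10})$. The function $b_j-b_{j-1}-v_{j-1}^\mu$ is supported in $Q_{j-1}$, which has measure $O(\nu^4)$. At $t=0$ it equals $\tilde v_{j-1}-v_{j-1}^\mu=O(N^{-2})$, and its time derivative is $O(\nu^3)$. Its $L^2$ norm at $t^+$ is therefore $O(T_j\nu^5)=O(\nu^{-5^+})$, and the first bound in \eqref{e} follows.

\emph{The effect of the collision.} Let $r_0=\av r$. On functions independent of $\theta$, the operator $D$ only costs a factor $\lambda$. Averaging $\cQ(r)$ in $\theta$ thus gives
\[
\partial_tr_0+\sigma D(b\av{v^2})+Lr_0+\sigma D(b^2r_0)\in\cC(\lambda^2N^{-3/2}).
\]
This first shows that $\partial_tr_0\in\cC(\lambda^4N^{-1})$, whence $r_0\in\cC(\lambda^4N^{-5/2})$. The last two terms on the left are then also in $\cC(\lambda^2N^{-3/2})$. Integrating in time, and using $b(t)=b(t^+)+O(\nu^4N^{-3/2})$ in $C^1$, we find
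\[
r_0(t^+)=-\sigma D\big(b(t^+)F\big)+O(\lambda^2N^{-3}),\qquad F=\int_{t^-}^{t^+}\av{v^2}\,dt.
\]
Fix $(x,y)\in Q_{j-1}$. As $t$ runs over $[t^-,t^+]$, the variable $X$ covers $[-2,2]$, and $a^2dt=\frac13\lambda N^{-5/2}dX$. Meanwhile
\[
\tau=\tau_j+O(\lambda N^{-3/2}),\qquad\omega+\varphi_j=y+\varphi_{j-1}+O(\lambda^2N^{-3/2}),\qquad|Y|\le\nu^2\lambda^{-2}.
\]
By \eqref{dens}, \eqref{tau} and the definitions of $d_{j-1}$ and $\eps_{j-1}$, we deduce that in $C^1(Q_{j-1})$
\[
F=\sigma d_{j-1}+\mu\eps_{j-1}\nu^{-1}\cos(y+\varphi_{j-1})+O(\nu^{2^+}\lambda^{-1}N^{-5/2}).
\]
In the region $z\ge\ell_{j-1}/4$, the functions $b_{j-1}$, $c_j$, $v$ and $r-r_0$ vanish at time $t^+$. There, at time $t^+$,
\[
U=\big(\tilde v_{j-1}-d_{j-1}D\tilde v_{j-1}\big)-\sigma\mu\eps_{j-1}\nu^{-1}D\big(\tilde v_{j-1}\cos(y+\varphi_{j-1})\big)+O(\eps_{j-1}\nu^{-7}).
\]
The first bracket is $v_{j-1}^0(t^+)+O(d_{j-1}^2\nu^2)$. In the second term we can replace $\tilde v_{j-1}(t^+)$ by $v_{j-1}^0(0)$. We can also replace $(v_{j-1}^\mu-v_{j-1}^0)(t^+)$ by its value at $t=0$. Each of these two replacements costs $O(\eps_{j-1}T_j\nu^3)=O(\eps_{j-1}\nu^{-7^+})$. All errors are supported in $Q_{j-1}$, so Lemma \ref{lem1}(c) at level $j-1$ yields
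\[
\|e\|_{L^2(z\ge\ell_{j-1}/4)}\lesssim\eps_{j-1}\big(\nu^{-5^+}+\lambda_{j-1}^{-1}\nu^{-3}\big).
\]
This is the second bound in \eqref{e}.
\end{proof}

\subsection{The case of infinitely many packets}
We next compare $U_j^\mu$ with exact solutions. The direct $L^2$ estimate allows errors to grow like $e^{2\tau}$, whereas the ripple only grows like $e^\tau$. We have to recover the exact rate.

\begin{lemma}\label{lem3}
Let $j\ge2$ and $0\le t_0\le T_j-1/\lambda$. Let $u$ be a smooth solution and $w=u-U_j^\mu$. If
\begin{equation}\label{hyp}
\|w(t_0)\|_{L^2}\le N^{-4},\qquad\|w(t_0)\|_{L^2(z\ge\ell/4)}\le\eps N^{-3},
\end{equation}
then $\|w(t)\|_{L^2}\le N^{-3}$ for $t_0\le t\le t^+$.
\end{lemma}

\begin{proof}
Let $h(t)=e^{\lambda(T_j-t)}$, so that $h\lesssim(\lambda\eps)^{-1}$. We use the weight
\[
\Phi=\Big(2+\tanh\frac z{N^2}\Big)\Big(1+\frac{h^2}{1+e^{\ell/2-z}}\Big)
\]
and the energy $E(t)=\int\Phi w^2$. We have $\Phi\ge1$, $\Phi_t\le0$ and $|\Phi''|+|\Phi'''|\lesssim\Phi'\lesssim\Phi$. Moreover $\Phi'\gtrsim N^{-2}\Phi$ on $\Omega=\{|z|\le3N^2\}$. By \eqref{hyp} and Lemma \ref{lem2},
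\[
E(t_0)\lesssim\lambda^{-2}N^{-6},\qquad\|\Phi^{1/2}\cR(U)\|_{L^2}\le N^{-4}.
\]
For $t_1\in[t_0,t^+]$ set
\[
A^2=\sup_{[t_0,t_1]}E+\int_{t_0}^{t_1}\!\!\int\Phi'|\nabla w|^2.
\]
By continuity in $t_1$, it suffices to show that $A\le N^{-3}$ implies $A\lesssim\lambda^{-1}N^{-3}$. Note that
\begin{equation}\label{diss}
\int_{t_0}^{t_1}\!\!\int_\Omega\Phi(|\nabla w|^2+w^2)\lesssim N^2A^2.
\end{equation}
We call a term \emph{harmless} if it is bounded by $\Gamma(t)E(t)$ with $\int\Gamma\,dt\lesssim1$, or if the time integral of its modulus is $O(\lambda^{-1/4}A^2+N^{-4}A)$. If the right side of \eqref{kato} is bounded above by harmless terms, Gronwall's lemma gives $A^2\lesssim E(t_0)+\lambda^{-1/4}A^2+N^{-4}A$, and we are done.

\emph{Step 1: the easy terms.} In \eqref{kato}, the term with $\cR(U)$ is harmless. So are the terms with $\Phi'''$ and $\Phi'$, by $|U|\lesssim1$ and \eqref{gn2}. By \eqref{gn}, $\int\Phi|DU||w|^3\lesssim NE\|w\|_{H^1(\Omega)}$, and by \eqref{diss} this has time integral $O(N^2A^3)=O(N^{-1}A^2)$. There remains
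\[
I=\int\Phi_tw^2-\sigma\int\Phi D(U^2)w^2.
\]
We have $|D(U^2)|\lesssim\lambda$ for $t\le t^-$, and $|D(U^2)|\lesssim N$ on $[t^-,t^+]$. Hence $I$ is bounded above by a harmless term for $t\ge T_j-1/\lambda$. From now on $t\le T_j-1/\lambda$, and $v=v_j^\mu$.

\emph{Step 2: the resonant frequencies.} Choose $\varrho(z)\in[0,1]$, supported in $[\ell,2N^2]$ and equal to $1$ on $[2\ell,N^2]$, with $|\varrho^{(k)}|\lesssim\ell^{-k}$. Put $W=h\varrho w$, so that $\|W\|_{L^2}^2\lesssim E$. Then
\[
\int\Phi_tw^2\le-4\lambda(1-e^{-\ell/2})\|W\|_{L^2}^2.
\]
By \eqref{pos}, on $\Pi(t)$ we have $\varrho=1$ and $\Phi=2h^2(1+O(T_j+h^{-2}))$. Moreover $U^2=b^2+v^2$ and $|D(b^2)|\lesssim\nu$, while Lemma \ref{lem1}(a) gives
\[
D(v^2)=4\lambda\Re(iB^2e^{2i\theta})+O(\lambda^{0^+}).
\]
Therefore
\begin{equation}\label{I}
I\le-4\lambda\|W\|_{L^2}^2+8\lambda\Big|\int B^2e^{2i\theta}W^2\Big|+C(\nu+\lambda T_j+\lambda h^{-2})E,
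\end{equation}
and the last term is harmless.

Denote frequencies by $\zeta=(\xi,\eta)$. Split $W=W_-+W_++W_1+W_2$ according to the four regions
\[
-\tfrac32N<\xi<0,\qquad0\le\xi<\tfrac32N,\qquad|\xi|\ge\tfrac32N,\ |\zeta|\le\lambda N,\qquad|\xi|\ge\tfrac32N,\ |\zeta|>\lambda N.
\]
Since $W$ is real and $|B|\le1$, we have $|\int B^2e^{2i\theta}W_-^2|\le\frac12\|W\|_{L^2}^2$. This contribution is cancelled exactly by the first term in \eqref{I}. The function $e^{2i\theta}W_+(W_++2W_-)$ has spectrum in $\{\xi\ge N/2\}$. Integrating by parts in $x$, its pairing with $B^2$ is $O(N^{-1}\|W\|_{L^2}^2)$, which gives a harmless term. We are left with
\begin{equation}\label{left}
\lambda\|W\|_{L^2}\big(\|W_1\|_{L^2(\Pi(t))}+\|W_2\|_{L^2}\big).
\end{equation}
By \eqref{diss}, $\|W_2\|_{L^2_{txy}}\le(\lambda N)^{-1}\|\nabla W\|_{L^2_{txy}}\lesssim\lambda^{-1}A$. The part of \eqref{left} containing $W_2$ thus has time integral $O(T_j^{1/2}A^2)$, and is harmless.

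\emph{Step 3: the frequencies which cross the packet.} The derivative of $\xi^3-3N^2\xi$ is at least $3N^2$ on each half-line $\pm\xi\ge\frac32N$. If $f$ has spectrum in $\{|\xi|\ge\frac32N\}$, Plancherel's theorem in $(t,y)$ therefore gives
\[
\sup_x\big\|(e^{-tL}f)(x-3N^2t,y)\big\|_{L^2_{ty}}\lesssim N^{-1}\|f\|_{L^2}.
\]
As $\Pi(t)$ has width $4N^{1/2}$ in $x$, Duhamel's formula yields
\begin{equation}\label{smooth}
\big\|\mathbf 1_{\Pi(t)}W_1\big\|_{L^2_{txy}}\lesssim N^{-3/4}\big(A+\|(\partial_t+L)W_1\|_{L^1_tL^2}\big).
\end{equation}
Since $U=v$ near the support of $\varrho$,
\[
(\partial_t+L)W=-\lambda W+h[L,\varrho]w-h\varrho\cR(U)-\sigma h\varrho D\big(v^2w+vw^2+\tfrac13w^3\big).
\]
We move all derivatives to the outside, project on the third region, where $|\zeta|\le\lambda N$, and estimate in $L^1_tL^2$. On the support of $\varrho$ we have $h\lesssim\Phi^{1/2}$. The first three terms are thus bounded by $\lambda A$, $(\lambda N)^2\ell^{-1}A=\lambda^3A$ and $N^{-4}$ respectively. The term $v^2w$ contributes $\lambda Na^2A=\lambda^2A$. For the last two terms we use Bernstein's inequality from $L^1$ to $L^2$, then \eqref{gn} and \eqref{diss}, and get
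\[
(\lambda N)^2A\int\|w\|_{L^2}\big(1+\|w\|_{H^1(\Omega)}\big)dt\lesssim\lambda^2N^2A(A+NA^2)\lesssim A.
\]
By \eqref{smooth}, the part of \eqref{left} containing $W_1$ has time integral $O\big(\lambda N^{-3/4}A(\lambda^3A+N^{-4})\big)$. It is harmless, and the proof is complete.
\end{proof}

For $J\ge2$, let $u_J^\mu$ be the smooth solution with datum
\begin{equation}\label{dataJ}
u_J^\mu(0)=U_J^\mu(0)=g+\sum_{l<J}\tilde v_l(0)+v_J^\mu(0).
\end{equation}
This datum lies in $B^0$ by \eqref{size}. The solution $u_J^\mu$ satisfies \eqref{hyp} at level $J$ with $t_0=0$. Suppose that it satisfies \eqref{hyp} at some level $j\ge3$. By Lemma \ref{lem3}, at time $t_j^+$ we have $u_J^\mu-U_{j-1}^\mu=w+e$, with $e$ as in \eqref{e} and
\[
\|w\|_{L^2}\le N_j^{-3}\le\tfrac12\eps_{j-1}N_{j-1}^{-3}\le\tfrac12N_{j-1}^{-4}.
\]
So \eqref{hyp} holds at level $j-1$ with $t_0=t_j^+$. By descending induction and Lemma \ref{lem3},
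\begin{equation}\label{casc}
\big\|(u_J^\mu-b_j-v_j^\mu)(t_j^-)\big\|_{L^2}\le N_j^{-3}\qquad\text{for all }2\le j\le J,\ \mu\in[0,1].
\end{equation}

\subsection{The case of arbitrary data with $s$ close to $1/4$}
We prove Theorem \ref{th2}(i); this subsection is independent of the previous three. Let
\[
\beta=\frac1{40},\qquad\gamma=2s+\frac\beta6-\frac12\in\Big[\frac1{6000},\frac1{240}\Big].
\]
By the scaling $u\mapsto\kappa u(\kappa^3t,\kappa x,\kappa y)$, we may assume that $\|u_0\|_{H^s}<2m_0$ and work on $[0,1]$. Here $N\ge1$ is dyadic, $1=\sum p_N(\zeta)$ is a smooth, even, nonnegative Littlewood-Paley partition, and $u_N=P_Nu$.

For a right-continuous $f:I\to L^2$, let $\|f\|_{V(I)}$ be the sum of $\sup_I\|f\|_{L^2}$ and the $2$-variation of $e^{tL}f(t)$ on $I$. We use two facts from \cite[Section 2]{HHK}. The first is the duality bound
\begin{equation}\label{dual}
\|f\|_{V(I)}\lesssim\sup_I\|f\|_{L^2}+\sup_{\|\psi\|_{V(I)}\le1}\Big|\int_I\!\int\psi\,(\partial_t+L)f\Big|.
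\end{equation}
The second is that linear or bilinear $L^p_tL^q_{xy}$ estimates for free solutions with $p>2$ extend to $V(I)$, because $V^2\subset U^p$.

On the region $|\xi|\sim N$, the kernel of $e^{-tL}$ is a product of one-dimensional kernels, and is $O(|Nt|^{-1/2}|t|^{-1/3})$. The same holds on $|\eta|\sim N$. The $TT^*$ argument gives $\|e^{-tL}P_Nf\|_{L^{24/5}_tL^4}\lesssim N^{-1/8}\|f\|_{L^2}$ for $N>1$. Hence, for $|I|\le1$ and $f$ with frequencies of size $N\ge 1$,
\begin{equation}\label{L4}
\|f\|_{L^4(I\times\R^2)}\lesssim|I|^{1/24}N^{-1/8}\|f\|_{V(I)},
\end{equation}
the case $N=1$ being Bernstein's inequality.

Next, suppose that $|\xi_1^2-\xi_2^2|\ge\Lambda$ on the spectra of $f_1$ and $f_2$, and that $\eta_2$ stays in an interval of length $H$. Then
\[
\|e^{-tL}f_1\,e^{-tL}f_2\|_{L^2_{txy}}\lesssim(H/\Lambda)^{1/2}\|f_1\|_{L^2}\|f_2\|_{L^2},
\]
see \cite{MP} or \cite[Section 2]{CK}. If all frequencies are $O(N)$ and $H\ge N^{-1}$, we interpolate with the trivial $L^\infty_tL^2$ bound and obtain, for $|I|\le1$,
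\begin{equation}\label{bil}
\|f_1f_2\|_{L^2(I\times\R^2)}\lesssim N^{0^+}(H/\Lambda)^{1/2}\|f_1\|_{V(I)}\|f_2\|_{V(I)}.
\end{equation}
The roles of $\xi$ and $\eta$ can be exchanged. In particular, the constant is $N^{-1^+}K^{1/2}$ for frequencies of sizes $N$ and $K\le N/64$.

Let $f_k$ have frequencies of size $N_k$, with $N_1\ge N_2\ge N_3\ge N_4$. Assume $\|f_k\|_{V(I)}\le N_k^{-s}$ and $|I|\le N_1^{-\beta}$. We claim that
\begin{equation}\label{quad}
\Big|\int_I\!\int f_1f_2f_3f_4\Big|\lesssim N_1^{(-4s)^+}\times
\begin{cases}N_1^{-3/4}&\text{if }N_4\le N_1/64,\\ N_1^{-1/2-\beta/6}&\text{in all cases.}\end{cases}
\end{equation}
Indeed, we may assume $N_1\sim N_2$. If $N_3\le N_2/64$, apply \eqref{bil} to $f_1f_3$ and $f_2f_4$. Otherwise $N_3\sim N_1$. If moreover $N_4\le N_1/64$, apply \eqref{bil} to $f_1f_4$ and \eqref{L4} to $f_2$ and $f_3$. In the remaining case, apply \eqref{L4} four times.

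For a smooth solution $u$ and $T\le1$, define
\[
\cN=\cN(T)=\sup_N\ \sup_{I\subset[0,T],\,|I|\le N^{-\beta}}N^s\|u_N\|_{V(I)},\qquad e_N(t)=\int u\,P_Nu.
\]
Note that $\|u_N\|_{L^2}^2\le e_N$, $\sum e_N=\|u\|_{L^2}^2$ and $\sum N^{2s}e_N\sim\|u\|_{H^s}^2$. We apply \eqref{dual} to $u_N$ and decompose $u^3$ dyadically. If $N_1$ is the largest of the four frequencies, we cut $I$ into $O((N_1/N)^\beta)$ intervals and use \eqref{quad}. The contribution to $N^s\|u_N\|_{V(I)}$ is $O\big((N/N_1)^{1+2s-\beta}N_1^{-\gamma^+}\cN^3\big)$, where $N_1^{-\gamma^+}$ stands for $N_1^{(-\gamma)^+}$. Summing, we get
\begin{equation}\label{ap1}
\cN\lesssim\sup_{N}\sup_{t\le T}N^se_N(t)^{1/2}+\cN^3.
\end{equation}

We now prove that
\begin{equation}\label{ap2}
|e_N(t)-e_N(0)|\lesssim N^{-2s-\gamma/2}\cN^4.
\end{equation}
We have $\frac d{dt}e_N=\frac{2\sigma}3\int u^3DP_Nu$. After symmetrization, this is a constant times the quadrilinear form on $\{\zeta_1+\dots+\zeta_4=0\}$ with multiplier
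\[
m_N=\sum_{k=1}^4(\xi_k+\eta_k)p_N(\zeta_k).
\]
Decompose the four factors into frequencies $N_1\ge\dots\ge N_4$, with $N_1\gtrsim N$, and cut $[0,t]$ into $O(N_1^\beta)$ intervals. It suffices to show that each dyadic quadruple contributes $O(N^{-2s}N_1^{-\gamma^+}\cN^4)$. If $N_4\le N_1/64$, \eqref{quad} gives the better bound $N^{-2s}N_1^{(1/4+\beta-2s)^+}\cN^4$.

Otherwise all four frequencies are comparable to $N$. Let $\rho=N^{1-\beta}$, let $\phi\in C_c^\infty(\R^2)$ equal $1$ on the unit disc, and set $\phi_k=\phi((\zeta_1+\zeta_k)/\rho)$. We split $m_N$ by means of
\[
1=\phi_2+(1-\phi_2)\phi_3+(1-\phi_2)(1-\phi_3)\phi_4+(1-\phi_2)(1-\phi_3)(1-\phi_4).
\]
The multiplier $m_N$ has size $N$, is smooth at scale $N$, and vanishes when $\zeta_1+\zeta_k=0$ for some $k\in\{2,3,4\}$. After a smooth truncation to $|\zeta_k|\lesssim N$, the first three pieces are therefore Fourier transforms of measures of mass $O(\rho)$, and the last one of a measure of mass $O(N)$. Our norms are translation invariant. So by \eqref{quad} the first three pieces contribute $N^\beta\rho N^{(-4s-1/2-\beta/6)^+}\cN^4=N^{-2s}N^{-\gamma^+}\cN^4$.

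On the support of the last piece, two of the numbers $|\xi_k|$, or two of the numbers $|\eta_k|$, differ by at least $\rho/10$. If not, $\sum\xi_k=0$ would force $|\xi_1+\xi_k|<3\rho/10$ for at least two indices $k\in\{2,3,4\}$, and likewise for $\eta$. Then $|\zeta_1+\zeta_k|<\rho$ for some $k$, a contradiction. Cut each spectrum into squares of side $\rho/100$. Only $O(N^{6\beta})$ quadruples of squares meet the support. For each of them, apply \eqref{bil} with $H\sim\rho$ and $\Lambda\sim\rho^2$ to the separated pair, and \eqref{L4} to the other two factors. The total is
\[
N^\beta\cdot N\cdot N^{6\beta}\cdot\rho^{-1/2}N^{-1/4}N^{(-4s)^+}\cN^4=N^{-2s}N^{(1/4-2s+15\beta/2)^+}\cN^4.
\]
Since $1/4-2s+15\beta/2<-1/20$, this proves \eqref{ap2}.

For a smooth solution, $\cN(T)$ is continuous in $T$ and $\cN(0)\lesssim\|u(0)\|_{H^s}$. If $m_0$ is small, \eqref{ap1} and \eqref{ap2} then give $\cN(1)\lesssim\|u(0)\|_{H^s}$. By \eqref{L4}, we also have $\|u_N\|_{L^4([0,1]\times\R^2)}\lesssim N^{-1/4}\cN$.

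Now let $u^{(J)}$ be smooth solutions with $u^{(J)}(0)\to u_0$ in $H^s$. They are bounded in $L^\infty_tH^s\cap L^4_{txy}$, and $\partial_tu^{(J)}$ is bounded in $L^{4/3}_tH^{-3}$. A subsequence thus converges in $C([0,1],L^2_{loc})$ to a distributional solution $u\in L^4_{txy}$, for which $\cN$ is finite. Each $u_N$ is absolutely continuous with values in $L^2$, and $\sum\|u_N\|_{L^4}<\infty$. Hence the proof of \eqref{ap2} applies to $u$, and in particular $u\in C([0,1],H^s)$.

That proof also shows that the series over $N$ and over the dyadic quadruples converges absolutely. Since $\sum_Nm_N=0$, we conclude that $\|u(t)\|_{L^2}=\|u_0\|_{L^2}$. Weak convergence and convergence of the norms, both uniform in $t$, give $u^{(J)}\to u$ in $C([0,1],L^2)$. Finally, by \eqref{ap2} the $H^s$ norms of the high frequencies are small uniformly in $J$ and $t$. The convergence thus holds in $C([0,1],H^s)$, and Theorem \ref{th2}(i) is proved.

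\subsection{End of the proofs}
\begin{proof}[Proof of Theorem \ref{th1}]
Let $s_1=\max(s,\frac14-\frac1{500})$, and choose $n\ge20$ such that $n(\frac14-s_1)\ge2$. By \eqref{size}, $\|v_j^\mu(0)\|_{H^{s_1}}\lesssim\lambda_j^{-1/2}$. The datum \eqref{datum} therefore satisfies $\|u_0-g\|_{H^{s_1}}\lesssim\lambda_1^{-1/2}$. Since $g\in C_c^\infty\cap B^0$ is arbitrary and $\lambda_1$ is as large as we wish, such data are dense in $B^s$.

For each $\mu$, the data \eqref{dataJ} tend to $u_0$ in $H^{s_1}$ as $J\to\infty$. By Theorem \ref{th2}(i), a subsequence of $(u_J^\mu)_J$ converges in $C([0,T],H^{s_1})$ to a solution $u^\mu\in L^4_{txy}$, with $T$ independent of $\mu$. Passing to the limit in \eqref{casc} and using \eqref{sep}, we get for all large $j$
\[
\|u^\mu(t_j^-)-u^{\mu'}(t_j^-)\|_{L^2}\ge\big(c|\mu-\mu'|-\lambda_j^{-1/2}\big)\lambda_j^{1/2}N_j^{-1/4}-2N_j^{-3}.
\]
If $\mu\ne\mu'$, the right side is positive for $j$ large. As $t_j^-\to0$, this proves (ii). The last assertion follows, since $u^0$ and $u^1$ are continuous in time and hence are distinct distributions on $(0,T')\times\R^2$ for every $0<T'\le T$.
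\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}(ii)]
Take $U=0$ and $\Phi=2+\tanh(z-l)$ in \eqref{kato}. By \eqref{gn2} and the smallness of $m_0$, every smooth solution satisfies
\begin{equation}\label{ks}
\sup_l\int_0^T\|u\|_{H^1(\Sigma_l)}^2\,dt\lesssim1+T.
\end{equation}
Now let $u$ and $U$ be two smooth solutions and $w=u-U$. The numbers $\kappa_l=\sup_{[0,T]\times\Sigma_l}|DU|$ are square summable, by the Sobolev embedding. Taking $\Phi=1$ in \eqref{kato} and using \eqref{gn}, we get
\[
\frac d{dt}\|w\|_{L^2}^2\lesssim\Big(\|D(U^2)\|_{L^\infty}+\Big(\sum_l\kappa_l^2\|w\|_{H^1(\Sigma_l)}^2\Big)^{1/2}\Big)\|w\|_{L^2}^2.
\]
By \eqref{ks} and Gronwall's lemma, $\sup_{[0,T]}\|w\|_{L^2}\le C(U,T)\|w(0)\|_{L^2}$, with a constant independent of $u$. The set
\[
\mathcal G=\bigcap_{k\ge1}\ \bigcup_{U\text{ smooth solution}}\Big\{u_0\in B^s:\ \|u_0-U(0)\|_{L^2}<\frac1{k\,C(U,k)}\Big\}
\]
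is a $G_\delta$ in $B^s$, and it is dense because it contains all smooth data. Let $u_0\in\mathcal G$. Any two smooth solutions with data close enough to $u_0$ in $L^2$ stay within $2/k$ of each other on $[0,k]$. This gives the convergence to a limit depending only on $u_0$. The limit solves the equation, since \eqref{gn} and \eqref{ks} bound the smooth solutions in $L^4_{loc}$.
\end{proof}

\end{document}
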